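\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\vol{\operatorname{vol}}
\def\supp{\operatorname{supp}}

\begin{document}

\title[Poisson statistics of inhomogeneous quadratic forms]
{Poisson statistics for the values of inhomogeneous quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a positive definite quadratic form in $k\geq 8$ variables and let $\alpha\in\RR^k$. We show that, for a dense set of pairs $(Q,\alpha)$, the sequence $Q(m-\alpha)^{k/2}$, $m\in\ZZ^k$, converges locally to a Poisson process. In particular, its gap distribution is exponential. Values are counted with multiplicity, the limit is taken through all energies, and there is no average over $Q$ or $\alpha$. One may take $Q=x_1^2+\dots+x_4^2+\sqrt2\,(x_5^2+\dots+x_8^2)$, with four explicit components of $\alpha$ and almost any choice of the other four. These flat tori with flux thus obey the complete prediction of Berry and Tabor.
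\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
According to the conjecture of Berry and Tabor \cite{BT}, the energy levels of a typical integrable system look locally like a Poisson process. The basic test case is the sequence
$$
0\leq\lambda_1\leq\lambda_2\leq\cdots\to\infty
$$
of values $Q(m-\alpha)$, listed with multiplicity. Here $Q$ is a positive definite quadratic form on $\RR^k$, the vector $\alpha\in\RR^k$ is fixed, and $m$ runs through a lattice $\cL\subset\RR^k$. Up to a constant factor, this is the spectrum of the Laplacian on a flat torus with Aharonov--Bohm flux $\alpha$.

Put $V=\vol\{Q\leq1\}/\vol(\RR^k/\cL)$. The numbers
$$
X_j=V\lambda_j^{k/2}
$$
have mean spacing one. We say that they have {\em Poisson statistics} if, for $X$ uniformly distributed in $[0,T]$, the point process $\sum_j\delta_{X_j-X}$ converges in distribution, as $T\to\infty$, to the Poisson process of intensity one. This implies (see \ref{gaps}) the exponential law for gaps,
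\begin{equation}\label{gaplaw}
\lim_{n\to\infty}\frac1n\#\{j\leq n: X_{j+1}-X_j>s\}=\e^{-s}\qquad(s>0).
\end{equation}

\subsection{}
Earlier work on flat tori concerns correlations of bounded order. Poisson pair correlation was established by Sarnak \cite{Sa} for almost all two-dimensional tori. Under explicit diophantine conditions it was proved by Eskin, Margulis and Mozes \cite{EMM}, by Marklof \cite{M1,M2} for $\|m-\alpha\|^2$ in all dimensions, by Margulis and Mohammadi \cite{MM}, and by Kim, Marklof and Welsh \cite{KMW}; see \cite{SV} for a rate. Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} treat the triple correlation on average. VanderKam \cite{VK} obtains the $\ell$-point correlation for almost all tori of dimension $k\geq2\ell$; see \cite{BL} for diagonal forms.

Finitely many correlations do not determine the gap distribution, and \cite{KMW} records that the conjecture had not been proved completely in any example. The nearest complete Poisson laws are those of Sinai \cite{Si} and Major \cite{Ma}, for lattice points near rough random curves, and of Rudnick, Sarnak and Zaharescu \cite{RSZ}, for $n^2\alpha$ mod $1$ along subsequences.

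\subsection{Theorem}\label{dense}
{\em Let $k\geq8$ and $\cL=\ZZ^k$. There is a dense set of positive definite forms $Q$ with the following property: the set of $\alpha\in\RR^k$ for which the $X_j$ have Poisson statistics is dense and has Hausdorff dimension at least $k-4$.}

\subsection{}\label{forms}
We now describe the forms and fluxes in question. Let $\langle x\rangle$ be the distance from $x$ to the nearest integer. Fix $\gamma>0$ with
\begin{equation}\label{gam}
\langle n\gamma\rangle\gg n^{-2}\qquad(n\geq1),
\end{equation}
for instance $\gamma=\sqrt2$. Put $d=k-4$, write $m=(a,b,z)\in\RR^2\times\RR^2\times\RR^d$, and let
\begin{align*}
Q(m)&=\|a\|^2+\gamma\|b\|^2+Q_1(z),\\
Q_1(z)&=z_1^2+z_2^2+\gamma(z_3^2+z_4^2)+Q_2(z_5,\dots,z_d),
\end{align*}
where $Q_2$ is an arbitrary positive definite form, absent if $k=8$. Let $\cL\subset\ZZ^k$ be a sublattice of index $L$.

Two vectors $\xi,\xi'\in\RR^2$ will be called {\em interlaced} if, first,
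\begin{equation}\label{weak}
\langle v\cdot\xi\rangle,\ \langle v\cdot\xi'\rangle\gg\exp(-\|v\|^{1/5})\qquad(0\neq v\in\ZZ^2),
\end{equation}
and if, second, for every large $R$ there are $p\in\ZZ^2$ and a positive integer $q$ coprime to $2L\|p\|^2$ such that
\begin{itemize}
\item[(a)] $\|\xi-p/q\|\leq R^{-k}$ or $\|\xi'-p/q\|\leq R^{-k}$;
\item[(b)] $v\cdot p\not\equiv0\bmod q$ for all $v\in\ZZ^2$ with $0<\|v\|<q^{1/4}$;
\item[(c)] $\log q/\log\log R\to\infty$ and $\log\log q/\log\log R\to0$ as $R\to\infty$.
\end{itemize}
Thus at every scale one of the two vectors is nearly rational.

\subsection{Theorem}\label{main}
{\em Let $k\geq8$, let $Q,\cL$ be as in \ref{forms}, and let $\xi,\xi'$ be interlaced. Then, for almost every $\beta\in\RR^{k-4}$, the sequence $X_j$ with $\alpha=(\xi,\xi',\beta)$ has Poisson statistics.}

\medskip
If $3\nmid L$, an interlaced pair is given by
\begin{equation}\label{example}
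\xi=\sum_{j=2,4,\dots}(9^{-n_j},3^{-n_j}),\qquad
\xi'=\sum_{j=3,5,\dots}(9^{-n_j},3^{-n_j}),\qquad n_j=2^{j!}.
\end{equation}
This is checked in Section \ref{secex}, where we also deduce Theorem \ref{dense}.

The parameters obtained here form a set of measure zero. We do not prove the conjecture for almost all $(Q,\alpha)$, for $\alpha=0$, or for $k<8$. Our convergence is in distribution, and we make no claim about higher moments.

\section{Rescaling}

\subsection{}
It is convenient to work with the $\lambda_j$ themselves. Near the energy $R^2t$ their mean density is $R^{k-2}\kappa(t)$, where
$$
\kappa(t)=\tfrac k2Vt^{k/2-1}.
$$
Let $\cR$ be the set of large powers $R$ of two for which the first alternative in (a) holds. We prove the following in Section \ref{secmain}.

\subsection{Theorem}\label{local}
{\em Let $\psi$ be a smooth probability density with compact support in $(0,\infty)$, and let $f:\RR\to[0,1]$ be smooth with compact support. Under the hypotheses of Theorem \ref{main}, for almost every $\beta$,
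$$
\int\psi(t)\prod_j\Big(1-f\big(R^{k-2}(\lambda_j-R^2t)\big)\Big)\,dt
\longrightarrow\int\psi(t)\,\e^{-\kappa(t)\int f}\,dt
$$
as $R\to\infty$ in $\cR$.}

\subsection{Theorem \ref{local} $\Rightarrow$ Theorem \ref{main}}
The number $1/\gamma$ also satisfies \eqref{gam}. Applying Theorem \ref{local} to $Q/\gamma$ as well, with the roles of $\xi$ and $\xi'$ exchanged, we get convergence along all powers of two.

We use countable dense families of $\psi$ and $f$. The $\psi$-mean number of points $s_j=R^{k-2}(\lambda_j-R^2t)$ in a fixed interval is bounded. Hence, for almost every $\beta$, the limit relation extends to all continuous $f$ of compact support with values in $[0,1]$, and then to all probability densities $\psi$ on $(0,\infty)$. This is convergence of Laplace functionals \cite{Ka}. So for $t$ with any such density, the pair $(t,\sum_j\delta_{s_j})$ converges in distribution to $(t,\Xi)$, where $\Xi$, given $t$, is a Poisson process of intensity $\kappa(t)$.

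For $X=VR^kt^{k/2}$ we have $X_j-X=\kappa(t)s_j+O(R^{-k})$, locally uniformly in $t$ and $s_j$. Therefore $\sum_j\delta_{X_j-X}$ converges to the Poisson process of intensity one when $X$ is uniform in $[0,cR^k]$, for any fixed $c>0$. Every sequence $T\to\infty$ has a subsequence along which $T\sim cR^k$, with $R$ a power of two and $c\in[1,2^k]$. \qed

\subsection{}\label{gaps}
To derive \eqref{gaplaw}, note that the probability of finding no $X_j$ in $(X,X+s]$ is
$$
\frac1T\sum_{X_j\leq T}(X_{j+1}-X_j-s)_++o(1).
$$
The sums are convex in $s$ and converge to $\e^{-s}$. Hence their right derivatives converge to $-\e^{-s}$, which is \eqref{gaplaw}.

\section{Outline of the proof of Theorem \ref{local}}

At energy $R^2$ we may replace $\xi$ by $p/q$. The values $\|a-p/q\|^2$ then occupy a proportion of about $1/q$ of an arithmetic progression of step $1/q$. For a given energy, about $q$ choices of $(b,z)$ place a term of this progression within a mean spacing of that energy. Each choice yields an eigenvalue with probability about $1/q$. We have to show that these events are nearly independent.

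Translate the first two coordinates of all the $z$'s by a common vector $x\in\ZZ^2$. This preserves the differences of the values $Q_1(z-\beta)$ modulo one, and changes their integer parts by linear forms in $x$. Correlations of every order are therefore controlled by Gowers norms (Section \ref{seclin}), and this needs only two coordinates, whatever the order. The relevant Gowers norms are smaller than any power of $q$ (Section \ref{secgow}). We may then replace the spectrum by its average over $p$, and a variance estimate shows that this average has nearly constant density (Section \ref{secav}).

A single irrational $\xi$ cannot be nearly rational at all scales. In the remaining ranges $\xi'$ takes over. The irrational ratio $\gamma$ keeps the two nearly rational planes from producing large multiplicities (Section \ref{secdio}).

Several of these ideas are borrowed. Passing to a rational approximant is the strategy of \cite{RSZ}. Alternating between two Liouville frequencies is a device of Yoccoz, used by Fayad \cite{Fa} to construct mixing flows. Deducing a Poisson law from averaged correlations of a thin set goes back to Gallagher \cite{Ga}. Section \ref{seclin} is a variant of the generalized von Neumann theorem of Green and Tao \cite{GT1}. For a fixed modulus, Gowers uniformity for binary quadratic forms is due to Matthiesen \cite{Mt}. Our much larger moduli require the quasi-polynomial estimates of Leng \cite{Le} and of Leng, Sah and Sawhney \cite{LSS}, which are used in a related way in \cite{AS}.

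From now on $R\in\cR$ is large. By (c),
\begin{equation}\label{sizes}
(\log R)^A=q^{o(1)},\qquad \exp((\log q)^A)=R^{o(1)}
\end{equation}
for each fixed $A$. A quantity is {\em negligible} if it is $O_A(q^{-A})$ for every $A$. Implied constants may depend on $Q,\cL,\xi,\xi',\psi,f$ and on the orders of moments and norms.

\section{Sums of two squares}\label{secgow}

\subsection{}\label{norms}
Given a scale $M$ and a function $F:\ZZ\to\CC$ supported in $|n|\ll M$, put $\partial_hF(n)=F(n+h)\overline{F(n)}$ and
$$
\|F\|_P^P=\frac1M\sum_n|F(n)|^P,\qquad
\|F\|_{U^\ell}^{2^\ell}=\frac1{M^{\ell+1}}\sum_{n,h_1,\dots,h_\ell\in\ZZ}\partial_{h_1}\cdots\partial_{h_\ell}F(n).
$$
For $\ell\geq2$ the second expression defines a norm. It is invariant under translation and under multiplication by $\e^{\i\theta n}$, and $\|F\|_{U^\ell}\ll\|F\|_{2^\ell}$; see \cite{GT1}.

Let $r(n)$ be the number of $w\in\ZZ[\i]$ with $|w|^2=n$. Shiu's theorem \cite{Sh} gives, for $\gcd(n_0,D)=1$ and $D\leq M^{1/2}$,
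\begin{equation}\label{shiu}
\sum_{n\leq M,\ n\equiv n_0\,(D)}r(n)^P\ll_P\frac M{\varphi(D)}(\log M)^{2^P}.
\end{equation}

\subsection{Proposition}\label{uniform}
{\em Let $M\asymp q^2R^2$. Let $c_1,c_2\in\ZZ[\i]$ satisfy $c_1\equiv c_2\bmod L$, $|c_1|^2\equiv|c_2|^2\bmod q$ and $\gcd(|c_1|^2,q)=1$. Put
$$
F(n)=\#\{w\equiv c_1\bmod qL:|w|^2=n\}-\#\{w\equiv c_2\bmod qL:|w|^2=n\}
$$
for $1\leq n\leq M$, and $F(n)=0$ otherwise. Then, for each $\ell\geq2$, the norm $\|F\|_{U^\ell}$ is negligible, uniformly in $c_1,c_2$.}

\subsection{}\label{tools}
We first state the results on nilsequences that we need, in the terminology of \cite{GT2,Le,LSS}. A nilsequence is $\phi(n)=\Phi(g(n)\Gamma)$, where $G/\Gamma$ is a filtered nilmanifold with a Mal'cev basis and $g$ is a polynomial sequence. All filtrations have bounded degree. The {\em step} of $\phi$ is the nilpotency class of $G$, and $G_{(s)}$ is the $s$th term of the lower central series, with $G_{(1)}=G$.

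We say that $\phi$ has {\em size} at most $H\geq10$ if $\dim G\leq\log H$ and both the complexity of $G/\Gamma$ and the Lipschitz norm of $\Phi$ are at most $H$. The Lipschitz norm includes the supremum. Write $H^*$ for $\exp((\log H)^{O(1)})$, with a constant depending only on the degree.

\smallskip
(I) {\em Inverse theorem} \cite[Theorem 1.2]{LSS}. Suppose $F$ is supported in $[1,M]$, with $|F|\leq1$ and $\|F\|_{U^\ell}\geq1/H$. Then $|\sum_nF(n)\phi(n)|\geq M/H^*$ for a nilsequence $\phi$ of degree $\ell-1$ and size at most $H^*$, with $|\phi|\leq1$.

\smallskip
(II) {\em Equidistribution} \cite[Theorem 3]{Le}; see also \cite[Section 5]{LSS}. Let $\phi$ have size at most $H$ and step at most $s$. Assume that $\Phi$ transforms under $G_{(s)}$ by a character $\chi$ of height at most $H$. Suppose $T\geq H^*$ and $|\sum_{h=1}^T\phi(h)|\geq T/H$. Then there are at most $\dim G$ horizontal characters $\eta_i:G\to\RR$, of height at most $H^*$, such that $\|\eta_i\circ g\|_{C^\infty[T]}\leq H^*$ and $\chi$ is trivial on $G'_{(s)}$, where $G'=\bigcap_i\ker\eta_i$. Here
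$$
\Big\|\sum_j\theta_j\binom nj\Big\|_{C^\infty[T]}=\max_{j\geq1}T^j\langle\theta_j\rangle.
$$

\smallskip
(III) {\em Factorization} \cite[Appendix A]{Le}. Let $\phi$ have size at most $H$. Let $\eta_i$ be horizontal characters of height at most $H$ with $\|\eta_i\circ g\|_{C^\infty[M]}\leq H$. Then $g=g_1g_2g_3$ with polynomial sequences $g_i$ as follows. On $[1,M]$, $g_1$ stays within $H^*$ of the identity and has increments at most $H^*/M$. The sequence $g_2$ takes values in $\bigcap_i\ker\eta_i$. The sequence $g_3$ is $H^*$-rational, and $g_3(n)\Gamma$ has period at most $H^*$.

\smallskip
We also use the standard operations on nilsequences, with the bounds given in the appendices of \cite{Le,LSS}. The following replace $H$ by $H^*$: products of boundedly many nilsequences, left translation of $\Phi$ by an element within $H$ of the identity, and passage to an $H$-rational subgroup or quotient. Moreover, up to a uniform error $1/H$, the function $\Phi$ is a sum of at most $H^*$ functions of Lipschitz norm at most $H^*$, each transforming under $G_{(s)}$ by a character of height at most $H^*$.

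\subsection{Proof of Proposition \ref{uniform}}
Fix $A$ and suppose that $\|F\|_{U^\ell}\geq q^{-A}$. In this proof $H$ denotes a quantity of the form $\exp((\log q)^{O(1)})$, which may grow from line to line. It does so a bounded number of times, so $H=M^{o(1)}$ by \eqref{sizes}. A {\em progression} is the intersection of a subinterval of $[1,M]$ with a residue class modulo some $D\leq H$. We shall prove that
\begin{equation}\label{corr}
\Big|\sum_{n\in J}F(n)\phi(n)\Big|\geq M/H
\end{equation}
for a progression $J$ and a nilsequence $\phi$ of size at most $H$. We then lower the step of $\phi$ to zero and reach a contradiction.

\subsubsection{}
Since $F$ is unbounded, we apply (I) to dual functions. This is the ``stashing'' argument of \cite{PP,Mn}. For functions $F_\epsilon$ supported in $[1,M]$, indexed by $\epsilon\in\{0,1\}^\ell$, set
$$
\Lambda=M^{-\ell-1}\sum_{n\in\ZZ,\,h\in\ZZ^\ell}\ \prod_\epsilon F_\epsilon(n+\epsilon\cdot h).
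$$
The Gowers--Cauchy--Schwarz inequality gives $|\Lambda|\leq\prod_\epsilon\|F_\epsilon\|_{U^\ell}$. If all $F_\epsilon$ equal $F$, then $\Lambda\geq q^{-2^\ell A}$. By \eqref{shiu}, $\|F\|_P\leq q$ for each fixed $P$. Hence the part of $F$ where $|F|>q^B$ has $\|\cdot\|_{2^\ell}$-norm at most $q^{2-B}$. Remove this part, with $B$ a large constant, in every position $\epsilon\neq0$, and divide by $q^B$. We obtain $|\Lambda|\geq1/H$ with $F_0=F$ and $|F_\epsilon|\leq1$ for $\epsilon\neq0$.

Fix $\epsilon\neq0$ and write $\Lambda=M^{-1}\sum_{n=1}^MF_\epsilon(n)K(n)$, where $K$ is supported in $[1,M]$ and is formed from the other functions. Then $|K|\ll\|F\|_1\ll1$ and $\|K\|_2^2\geq1/H$. But $\|K\|_2^2$ is the value of $\Lambda$ with $\overline K$ in position $\epsilon$, so $\|K\|_{U^\ell}\geq1/H$. By (I) we may replace $F_\epsilon$ by a nilsequence bounded by one and restricted to $[1,M]$, and still have $|\Lambda|\geq1/H$.

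Do this for each $\epsilon\neq0$ in turn, and then fix $h$ by the pigeonhole principle. This proves \eqref{corr}, with $J$ an interval.

\subsubsection{}
Suppose \eqref{corr} holds with step at most $s$, where $s\geq1$. As $\|F\|_1\ll1$, we may assume that $\Phi$ transforms under $G_{(s)}$ by a character $\chi$ of height at most $H$. For $i=1$ or $i=2$, the sum of $\phi(|w|^2)$ over $w\equiv c_i\bmod qL$ with $|w|^2\in J$ has modulus at least $M/H$.

Let $D$ be $qL$ times the modulus of $J$. Fix the imaginary part of $w$, and the sign and the class modulo $D$ of its real part. This splits the sum into $O(DM^{1/2})$ pieces, and for one of them
$$
\Big|\sum_{h=1}^T\phi(|w_0+Dh|^2)\Big|\geq M^{1/2}/H,\qquad M^{1/2}/H\leq T\ll M^{1/2},\quad|w_0|\ll M^{1/2}.
$$
If $(G_j)$ is the filtration of $G$, then $h\mapsto g(|w_0+Dh|^2)$ is polynomial for the filtration $(G_{\lceil j/2\rceil})$. This filtration has twice the degree and the same Mal'cev basis. So (II) supplies characters $\eta_i$ and a subgroup $G'$.

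Let $\eta$ be one of the $\eta_i$, and write $\eta(g(n))=\sum_j\theta_j(n-|w_0|^2)^j$. Then
$$
\eta\big(g(|w_0+Dh|^2)\big)=\sum_j\theta_j(Bh+D^2h^2)^j,\qquad B=2D\operatorname{Re}w_0 .
$$
After multiplying $\eta$ by a bounded positive integer, the coefficient of $h^{2j}$ is within $HM^{-j}$ of an integer for each $j\geq1$. This coefficient equals
$$
D^{2j}\theta_j+\sum_{i>j}B_{ij}\theta_i,\qquad B_{ij}\in\ZZ,\quad|B_{ij}|\leq HM^{i-j}.
$$
Downward induction on $j$ gives a positive integer $D'\leq H$ with $\langle D'\theta_j\rangle\leq HM^{-j}$ for all $j\geq1$. Since $|w_0|^2$ is an integer of size $O(M)$, it follows that $\|D'\eta\circ g\|_{C^\infty[M]}\leq H$. Multiplication by $D'$ does not change the kernel of $\eta$. Thus (III) gives $g=g_1g_2g_3$ with $g_2$ in $G'$.

Split $J$ into at most $H$ progressions on which $g_3(n)\Gamma$ is a fixed coset $y_3\Gamma$, with $y_3$ of bounded coordinates. Take them so short that replacing $g_1(n)$ by a constant $y_1$ on each changes the sum in \eqref{corr} by less than half its lower bound. On one of these progressions, \eqref{corr} then holds for the sequence
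$$
\Phi\big(y_1y_3\cdot y_3^{-1}g_2(n)y_3\,\Gamma\big).
$$
The subgroup $G'$ contains $[G,G]$ and is therefore normal, so $y_3^{-1}g_2y_3$ is a polynomial sequence in $G'$. The function $y\mapsto\Phi(y_1y_3y\Gamma)$ on $G'$ is invariant under $G'_{(s)}$, because this group is central in $G$ and $\chi$ is trivial on it. It descends to $G'/G'_{(s)}$. Hence \eqref{corr} holds with step at most $s-1$.

\subsubsection{}
At step zero, \eqref{corr} says $|\sum_{n\in J}F(n)|\geq M/H$. Let $D$ again be $qL$ times the modulus of $J$. Write $D=D_1D_2$, where $D_2$ is the largest divisor of $D$ coprime to $q$. Since $q$ is odd, Hensel's lemma gives an integer $\nu\equiv1\bmod q$ with $\nu^2|c_1|^2\equiv|c_2|^2\bmod D_1$. Choose $\zeta\in\ZZ[\i]$ with
$$
\zeta\equiv c_2(\nu c_1)^{-1}\bmod D_1,\qquad\zeta\equiv1\bmod D_2.
$$
Then $|\zeta|^2\equiv1\bmod D$ and $\zeta c_1\equiv c_2\bmod qL$. Multiplication by $\zeta$ shows that the two terms in $\sum_{n\in J}F(n)$ count the points of the same annulus in equally many classes modulo $D$. The counts for any two classes differ by $O(M^{1/2})$. So $\sum_{n\in J}F(n)\ll D^2M^{1/2}$, a contradiction for large $R$. \qed

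\section{Linear forms}\label{seclin}

\subsection{}
From here on the norms of \ref{norms} are taken at a scale $N\asymp qR^2$. For $0\neq u\in\ZZ^2$, let $u^*$ be the primitive vector in the direction of $u$. Call $u$ {\em long} if $u\neq0$ and $\|u^*\|\geq R/q^3$. Summing over $u^*$ shows that only $O(R^2/q^3)$ vectors of norm $O(R)$ fail to be long. Put
$$
\cX=L\ZZ^2\cap[0,R/2]^2 .
$$

\subsection{Lemma}\label{neumann}
{\em Let $F_1,\dots,F_\ell$ be supported in $|n|\ll N$. Let $u_1,\dots,u_\ell\in\ZZ^2$ have norm $O(R)$, with $u_j-u_1$ long for $j\geq2$. If $|\chi|\leq1$, then
$$
\frac1{N\#\cX}\sum_{x\in\cX}\chi(x)\sum_n\prod_{j=1}^\ell F_j(n-2qx\cdot u_j)
\ll q^{O(1)}\|F_1\|_{U^{\ell+1}}\prod_{j=2}^\ell\|F_j\|_{2^\ell}.
$$}

\begin{proof}
By shifting $n$ we may assume $u_1=0$. Extend $\chi$ by zero to $L\ZZ^2$. Replace $(n,x)$ by
$$
\Big(n+h_1+2q\sum_{j\geq2}h_j\cdot u_j,\ \ x+\sum_{j\geq2}h_j\Big)
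$$
and average over $h_1\in\{1,\dots,N\}$ and $h_2,\dots,h_\ell\in\cX$. The new variables $(n,x)$ lie in a box with $O(NR^2)$ points.

For fixed $(n,x)$, the factor $\chi$ does not depend on $h_1$, and for $j\geq2$ the factor $F_j$ does not depend on $h_j$. We remove these factors by $\ell$ applications of the Cauchy--Schwarz inequality. The average over $h$ is then at most $B(n)^{1/2^\ell}$ times the product of the $L^{2^\ell}$-means over $h$ of the factors $F_2,\dots,F_\ell$. Here $B(n)\geq0$ is the $2^\ell$th power of the box norm of $h\mapsto F_1(n+h_1+2q\sum h_j\cdot u_j)$. By H\"older's inequality in $(n,x)$, it remains to prove
$$
\frac1N\sum_{n\in\ZZ}B(n)\ll q^{2\ell}\|F_1\|_{U^{\ell+1}}^{2^\ell}.
$$
We have
$$
\sum_nB(n)=\sum_{y\in\ZZ^\ell}\pi(y)\sum_n\partial_{y_1}\cdots\partial_{y_\ell}F_1(n),
$$
where $\pi$ is the law of $y_1=h_1-h_1'$, $y_j=2q(h_j-h_j')\cdot u_j$ for two independent copies $h,h'$. A line perpendicular to a long vector contains $O(q^3)$ points of $\cX$. Hence $\sum_y\pi(y)^2\leq\max\pi\ll(q^4/N)^\ell$. The squared moduli of the inner sums add up to $N^{\ell+2}\|F_1\|_{U^{\ell+1}}^{2^{\ell+1}}$. One more use of the Cauchy--Schwarz inequality gives the claim.
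\end{proof}

\section{Diophantine conditions}\label{secdio}

\subsection{}\label{setup}
Since $L\ZZ^k\subset\cL$, we may assume $\beta\in[0,L]^d$. Let $\supp f\subset[-S,S]$, and put $\Delta=R^{k-2}$ and $f_R(E)=f(\Delta E)$. For a function $W$ of the energy $E$, write
$$
\EE W=\int\psi(t)W(R^2t)\,dt .
$$
Uniformly in $\lambda$, we have
\begin{equation}\label{one}
\EE\,1\{|\lambda-E|\leq2S/\Delta\}\ll R^{-k}.
\end{equation}

Let $\cP$ be a set of representatives, of norm $O(q)$ and including $p$, for the classes $p'\in(\ZZ/qL\ZZ)^2$ with
$$
p'\equiv p\bmod L,\qquad\|p'\|^2\equiv\|p\|^2\bmod q.
$$
They are distinct modulo $q$, and $\#\cP\geq\varphi(q)=q^{1-o(1)}$. Put $\lambda_m(p')=Q(m-(p'/q,\xi',\beta))$. Choose an integer constant $C$ such that $f_R(\lambda_m(p')-E)\neq0$ and $E\in R^2\supp\psi$ together imply that $a-p'/q$, $b$ and $z$ have norm less than $CR$. Set $N=C^2qR^2$.

Let $n_0\in\{1,\dots,q\}$ be congruent to $\|p\|^2$ modulo $q$. Then $\|qa-p'\|^2=n_0+qn$ for an integer $n\geq0$, and
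$$
\lambda_m(p')=\frac nq+\mu_b+\omega_z,\qquad
\mu_b=\gamma\|b-\xi'\|^2+\frac{n_0}{q^2},\qquad\omega_z=Q_1(z-\beta).
$$
Let $\cB_0$ be the set of $b\in\ZZ^2$ with $\|b\|\leq CR$. A pair $b,b'\in\cB_0$ is {\em resonant} if $\langle q(\mu_b-\mu_{b'})\rangle\leq2qS/\Delta$. Let $\cB$ be the set of $b\in\cB_0$ such that $|\mu_b-\mu_{b'}|>2S/\Delta$ for every other $b'\in\cB_0$.

\subsection{Proposition}\label{counts}
{\em {\rm(i)} There are $O(R^2\log R)$ resonant pairs.

{\rm(ii)} $\#(\cB_0\setminus\cB)\ll R^2/\log R$.

{\rm(iii)} Uniformly in $h\in\ZZ$, there are $O(R^2q^{-1/8}\log R)$ pairs $a\neq a'$ in $\ZZ^2$ of norm $O(R)$ with $\|qa-p\|^2-\|qa'-p\|^2=qh$.}

\medskip
All three bounds come from the next lemma.

\subsection{Lemma}\label{lines}
{\em Let $1\leq K\leq R$. Let $A$ be a set of nonzero vectors in $\ZZ^2$ of norm $O(R)$, such that distinct points of $A-A$ are at least $K$ apart. For each $v\in A$ choose a line perpendicular to $v$. Then there are $O(R^2K^{-1/2}\log R)$ pairs $(v,b)$ in which $b\in\ZZ^2$ lies on the line of $v$ and has norm $O(R)$.}

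\begin{proof}
The number of pairs is $\ll\sum_{v\in A}R/\|v^*\|$. For primitive $u$, let $j(u)\leq\infty$ be the least positive integer $j$ with $ju\in A-A$. Then $A$ contains $O(1+R/(j(u)\|u\|))$ multiples of $u$.

Since $\#A\ll R^2/K^2$, the terms $1$ contribute $\ll R(\#A)^{1/2}\ll R^2/K$. The other terms contribute $\ll R^2\sum_u j(u)^{-1}\|u\|^{-2}$. The part of this sum with $j(u)>K^{1/2}$ is $O(K^{-1/2}\log R)$. The rest is at most
$$
\sum_{j\leq K^{1/2}}j\sum_{0\neq v\in A-A}\|v\|^{-2}\ll K^{-1}\log R .
$$
\end{proof}

\subsection{Proof of Proposition \ref{counts}}
For $v=b-b'\neq0$ we have
$$
\mu_b-\mu_{b'}=\gamma(j-2v\cdot\xi'),\qquad j=2b\cdot v-\|v\|^2=O(R^2).
$$
When $v$ and $j$ are fixed, $b$ lies on a line perpendicular to $v$.

(i) Two resonant pairs with the same $v$ and with $j\neq j'$ would give
$$
q^{-2}R^{-4}\ll\langle q(j-j')\gamma\rangle\ll qR^{2-k},
$$
by \eqref{gam}. This is false, since $k\geq8$. So $v$ determines $j$, and we apply the lemma with $K=1$. The diagonal adds $O(R^2)$ pairs.

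(ii) If $|\mu_b-\mu_{b'}|\leq2S/\Delta$, then $\langle2v\cdot\xi'\rangle\leq1/R$ and $v$ determines $j$. Let $A$ be the set of these $v$. A difference $v'$ of two points of $A-A$ has $\langle2v'\cdot\xi'\rangle\leq4/R$. By \eqref{weak} we may take $K=(\log R)^4$.

(iii) With $v=a-a'$, the equation reads $q(2a\cdot v-\|v\|^2)-2p\cdot v=h$. It fixes $p\cdot v$ modulo $q$, and for given $v$ it confines $a$ to a line perpendicular to $v$. By (b) we may take $K=q^{1/4}$. \qed

\section{The averaged spectrum}\label{secav}

\subsection{}
For $p'\in\cP$, $c\in(\ZZ/L\ZZ)^2$ and $0\leq n<N$, put
$$
\rho_{p',c}(n)=\#\{a\equiv c\bmod L:\ \|qa-p'\|^2=n_0+qn\},
$$
and let $\rho_{p',c}$ vanish for other $n$. Write $\rho_c=\rho_{p,c}$, and let $\bar\rho_c$ be the mean of $\rho_{p',c}$ over $\cP$. The vector $qa-p'$ determines $p'$, so $\sum_{p'}\rho_{p',c}(n)\leq r(n_0+qn)$. By \eqref{shiu},
\begin{equation}\label{rho}
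\|\rho_c\|_P\leq q^{o(1)},\qquad\|\bar\rho_c\|_P\leq q^{-1+o(1)}.
\end{equation}
Apply Proposition \ref{uniform} with $M=qN$, $c_1=qc-p$ and $c_2=qc-p'$. The substitution $n\mapsto n_0+qn$ changes only the normalization of the Gowers norm, by a power of $q$. Hence
\begin{equation}\label{small}
\|\rho_c-\bar\rho_c\|_{U^\ell}\ \text{ is negligible for each }\ell\geq2 .
\end{equation}

For $z\in\ZZ^d$ and $E\in\RR$, define
$$
Y_z(E)=\sum_{b\in\cB}\ \sum_{c:\,(c,b,z)\in\cL}\ \sum_n\rho_c(n)\,f_R\Big(\frac nq+\mu_b+\omega_z-E\Big).
$$
Define $\bar Y_z$ in the same way with $\bar\rho_c$ in place of $\rho_c$. Define $Z_z$ with $\bar\rho_c$, and with $\cB_0$ in place of $\cB$. Let $Y,\bar Y,Z$ be the corresponding sums over $z$. For $E\in R^2\supp\psi$ we have
\begin{equation}\label{Z}
Z(E)=\frac1{\#\cP}\sum_{p'\in\cP}\sum_{m\in\cL}f_R(\lambda_m(p')-E).
\end{equation}
Finally, put $\theta(E)=\kappa(E/R^2)\int f$.

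\subsection{Proposition}\label{variance}
{\em For almost every $\beta$, we have $\EE(Z-\theta)^2\leq q^{-1/2}$ for all large $R\in\cR$.}

\begin{proof}
We show that the mean of $\EE(Z-\theta)^2$ over $\beta\in[0,L]^d$ is at most $q^{-1+o(1)}$. Markov's inequality and the Borel--Cantelli lemma then finish the proof, because $\sum_{R\in\cR}q^{-1/4}<\infty$ by \eqref{sizes}.

Integrating \eqref{Z} term by term gives a Riemann sum, so $\EE Z\theta=\EE\theta^2+O(R^{-1})$.

Next, two terms of $Z_z$ can overlap only if $b,b'$ are resonant, and this pair then determines $n-n'$. Proposition \ref{counts}(i) and \eqref{rho} give, for every $\beta$,
\begin{equation}\label{diag}
\EE\sum_zZ_z^2\ll R^d\cdot R^{-k}\cdot R^2\log R\cdot N\max_c\|\bar\rho_c\|_2^2\leq q^{-1+o(1)}.
\end{equation}

It remains to show that the mean of $\EE\sum_{z\neq z'}Z_zZ_{z'}$ is $\EE\theta^2+O(R^{-\delta})$ for some $\delta>0$. Let $\sigma(s)$ be the density of the image of Lebesgue measure on $\RR^d$ under $Q_1$. For $u\neq0$, the image under $y\mapsto(Q_1(y),Q_1(y+u))$ has density
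$$
\sigma(s,s';u)=\frac{\text{const}}{Q_1(u)^{1/2}}\Big(s-\frac{(s'-s-Q_1(u))^2}{4Q_1(u)}\Big)_+^{(d-3)/2}.
$$
This follows by splitting $y$ into its components along $u$ and $Q_1$-orthogonal to $u$. By Fubini's theorem, $\int\sigma(s,s';u)\,du=\sigma(s)\sigma(s')$ almost everywhere.

Fix $p',p''\in\cP$, and write the two lattice points as $(v,z)$ and $(v',z+u)$, with $v,v'\in\ZZ^4$. Let $Q_0(a,b)=\|a\|^2+\gamma\|b\|^2$, and put
$$
A=R^{-2}Q_0(v-(p'/q,\xi')),\qquad A'=R^{-2}Q_0(v'-(p''/q,\xi')).
$$
The mean over $\beta$ and the sum over $z$ in a class modulo $L$ unfold to an integral over $z-\beta\in\RR^d$. The contribution of $p',p''$ becomes
$$
\frac1{R^{8+d}}\sum_{\substack{v,v',u\\ u\neq0}}\tau(v,v',u)\iiint\psi(t)f(s)f(s')\,
\sigma\Big(t-A+\frac s{R^k},\,t-A'+\frac{s'}{R^k};\frac uR\Big)\,ds\,ds'\,dt .
$$
Here $\tau$ is the proportion of classes $z$ for which both points lie in $\cL$. It has period $L$ and mean $L^{-2}$.

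Only $v,v',u$ of norm $O(R)$ contribute. Fix a small $\varepsilon>0$. The terms with $\|u\|\leq R^{1-\varepsilon}$ give $O(R^{-\varepsilon})$, and so does the corresponding part of the integral over $u$. On the remaining range, $\sigma$ is H\"older continuous with exponent $\frac12$ and constant $R^{O(\varepsilon)}$, since $d\geq4$. Up to $O(R^{-\delta})$, uniformly in $p',p''$, the Riemann sum is therefore
$$
\Big(\int f\Big)^2\int\psi(t)\Big(\frac1L\int_{\RR^4}\sigma(t-Q_0(v))\,dv\Big)^2dt=\EE\theta^2 .
$$
\end{proof}

\subsection{}\label{active}
Call $(b,z)\in\cB_0\times\ZZ^d$ {\em active at} $E$ if
$$
\langle q(\mu_b+\omega_z-E)\rangle\leq qS/\Delta.
$$
This depends only on $E$ modulo $1/q$. Let $M_z(E)$ be the number of $b$ for which $(b,z)$ is active. The support of $f_R$ is shorter than $1/q$. Hence, for fixed $y$, the function $n\mapsto Y_z(y+n/q)$ is a linear combination, with coefficients in $[0,1]$, of at most $L^2M_z(y)$ translates of the $\rho_c$. The same holds for $\bar Y_z$ and $Z_z$ with the functions $\bar\rho_c$, and for $Y_z-\bar Y_z$ with the functions $\rho_c-\bar\rho_c$.

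Write $\underline z=(z_1,z_2)$. Let $\cG$ be the set of $E\in\RR$ at which the active pairs with $\|z\|\leq(C+2)R$ have these two properties:
\begin{itemize}
\item[(1)] there are at most $q\log R$ of them;
\item[(2)] if $(b,z),(b',z')$ are among them and $z\neq z'$, then $\underline z-\underline z'$ is long.
\end{itemize}
The set $\cG$ has period $1/q$. Write $E=y+n/q$ with $0\leq y<1/q$, and apply Minkowski's inequality in $n$. From (1) and \eqref{rho} we get, for each fixed $P$,
\begin{equation}\label{moments}
\EE\,1_\cG Z^P\leq q^{o(1)},\qquad\EE\,1_\cG Y^P\leq q^{P+o(1)}.
\end{equation}

\subsection{Lemma}\label{good}
{\em For almost every $\beta$, we have $\EE(1-1_\cG)\to0$, and $\EE|1_\cG\bar Y-\theta|^P\to0$ for every $P\geq1$.}

\begin{proof}
The mean number of active pairs over a period is $O(R^{k-2}q/\Delta)=O(q)$. So (1) fails on a proportion $O(1/\log R)$ of the period.

For $z\neq z'$, the difference $\omega_z-\omega_{z'}$ is an affine function of $\beta$ whose gradient has norm $\gg1$. Thus $(b,z)$ and $(b',z')$ are both active for a proportion $O((q/\Delta)^2)$ of all $(\beta,E)$. There are $O(R^{2k-4}q^{-3})$ such choices with $\underline z-\underline z'$ not long. So the proportion of the period on which (2) fails has mean $O(1/q)$ over $\beta$. This is summable over $\cR$, and the first assertion follows.

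By the Cauchy--Schwarz inequality, Proposition \ref{variance} and \eqref{moments}, we have $\EE\,1_\cG|Z-\theta|^P\leq q^{-1/4+o(1)}$. Also $0\leq\bar Y\leq Z$, and $\EE(Z-\bar Y)\ll1/\log R$ by \eqref{one} and Proposition \ref{counts}(ii). Hence $1_\cG\bar Y-\theta$ tends to zero in probability and has bounded moments of every order. This gives the second assertion.
\end{proof}

\section{The main theorem}\label{secmain}

\subsection{}
The function $Y_z$ is a sum of terms $f_m=f_R(\lambda_m(p)-E)\in[0,1]$ over lattice points $m=(a,b,z)$. With $m,m'$ running over the same points, put
$$
G_z=1-\prod_m(1-f_m),\qquad D_z=\sum_{m\neq m'}f_mf_{m'},\qquad D=\sum_zD_z .
$$
Then
\begin{equation}\label{GD}
0\leq G_z\leq1,\qquad0\leq Y_z-G_z\leq D_z\leq Y_z^2 .
\end{equation}
In this section $z_1,\dots,z_\ell$ denote points of $\ZZ^d$, and $\sum^*$ runs over tuples of distinct points. The proof rests on two lemmas.

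\subsection{Lemma}\label{transfer}
{\em Let $W^{(1)}_z=Y_z-\bar Y_z$, and let each of the families $W^{(2)}_z,\dots,W^{(\ell)}_z$ be one of $Y_z$, $\bar Y_z$, $D_z$. Then
$$
I=\EE\,1_\cG{\sum}^*W^{(1)}_{z_1}\cdots W^{(\ell)}_{z_\ell}
$$
is negligible.}

\begin{proof}
Regard $x\in\cX$ as a vector in the first two coordinates of $\ZZ^d$. Then
$$
\omega_{z+x}=\omega_z+2x\cdot\underline z+\vartheta(x),\qquad\vartheta(x)=\|x\|^2-2x\cdot\underline\beta .
$$
Each $W^{(j)}_z(E)$ depends only on $E-\omega_z$ and on $z$ modulo $L$. Therefore
$$
W^{(j)}_{z+x}(E+\vartheta(x))=W^{(j)}_z(E-2x\cdot\underline z).
$$
Since $2x\cdot\underline z$ is an integer, $(b,z+x)$ is active at $E+\vartheta(x)$ exactly when $(b,z)$ is active at $E$.

In $I$, replace $z_j$ by $z_j+x$ and $E$ by $y+n/q+\vartheta(x)$, and average over $x$. With $F_j(n)=W^{(j)}_{z_j}(y+n/q)$, we obtain
\begin{multline*}
I=\frac1{R^2}\int_0^{1/q}{\sum}^*\ \frac1{\#\cX}\sum_{x\in\cX}1_\cG(y+\vartheta(x))\\
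\times\sum_n\psi\Big(\frac{y+n/q+\vartheta(x)}{R^2}\Big)\prod_{j=1}^\ell F_j(n-2qx\cdot\underline z_j)\,dy .
\end{multline*}
Fix $y$. We may assume that $y+\vartheta(x_0)\in\cG$ for some $x_0\in\cX$. Translation by $x_0$ shows that the pairs active at $y$ with $\|z\|\leq(C+1)R$ satisfy (1) and (2). A tuple contributes only if $\|z_j\|\leq(C+1)R$ and $M_{z_j}(y)\geq1$ for all $j$. So at most $(q\log R)^\ell$ tuples contribute. For each of them, the differences $\underline z_j-\underline z_1$ with $j\geq2$ are long, and $M_{z_j}(y)\leq q\log R$.

The $F_j$ are supported in $|n|\ll N$. By \ref{active}, \eqref{rho} and \eqref{GD}, we have $\|F_j\|_{2^\ell}\leq q^{O(1)}$. By \ref{active} and \eqref{small}, $\|F_1\|_{U^{\ell+1}}$ is negligible.

Now write $\psi$ as the integral of its Fourier transform. This replaces the weight by a character $\e^{\i\tau n}$ times a function of $x$ of modulus one. The character can be absorbed into $F_1$, at the cost of another such function of $x$, and this does not change $\|F_1\|_{U^{\ell+1}}$. By Lemma \ref{neumann}, each tuple contributes $N$ times a negligible quantity. Since $N\ll qR^2$, the lemma follows.
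\end{proof}

\subsection{Lemma}\label{double}
{\em For each integer $P\geq0$, we have $\EE\,1_\cG D\,\bar Y^P\to0$.}

\begin{proof}
A nonzero term of $D_z$ comes from distinct points $(a,b,z)$ and $(a',b',z)$ whose values differ by at most $2S/\Delta$. The pair $b,b'$ is resonant and determines $\|qa-p\|^2-\|qa'-p\|^2$. Moreover $a\neq a'$, by the definition of $\cB$. By \eqref{one} and Proposition \ref{counts}(i) and (iii),
$$
\EE D\ll R^{d-k}\cdot R^2\log R\cdot R^2q^{-1/8}\log R\leq q^{-1/8+o(1)}.
$$
This disposes of the set where $\bar Y^P\leq q^{1/16}$. By \eqref{moments}, the rest of $\cG$ has negligible probability, while $\EE\,1_\cG D^2\leq\EE\,1_\cG Y^4\leq q^5$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Take $\beta$ as in Lemma \ref{good}. By (a), replacing $\xi$ by $p/q$ moves each relevant value by $O(R^{1-k})=O(1/(R\Delta))$. By \eqref{one}, this changes the integral in the theorem by $O(1/R)$. Deleting the points with $b\notin\cB$ changes it by $O(1/\log R)$. So it suffices to prove
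\begin{equation}\label{goal}
\EE\,1_\cG\prod_z(1-G_z)\to\EE\,\e^{-\theta}.
\end{equation}
The right-hand side does not depend on $R$.

Fix $\ell\geq1$, and write $S_\ell(W)=\sum^*W_{z_1}\cdots W_{z_\ell}$. By \eqref{GD},
$$
0\leq S_\ell(Y)-S_\ell(G)\leq\ell\,{\sum}^*Y_{z_1}\cdots Y_{z_{\ell-1}}D_{z_\ell}.
$$
Lemma \ref{transfer} lets us replace the factors $Y_z$ by $\bar Y_z$ one at a time. Hence
$$
\EE\,1_\cG\big(S_\ell(Y)-S_\ell(G)\big)\leq\ell\,\EE\,1_\cG D\,\bar Y^{\ell-1}+o(1),
$$
which tends to zero by Lemma \ref{double}. In the same way,
$$
\EE\,1_\cG S_\ell(Y)=\EE\,1_\cG S_\ell(\bar Y)+o(1).
$$
We have $S_1(\bar Y)=\bar Y$, and for $\ell\geq2$,
$$
0\leq\bar Y^\ell-S_\ell(\bar Y)\leq\ell^2\,\bar Y^{\ell-2}\sum_z\bar Y_z^2\leq\ell^2\,\bar Y^{\ell-1}\Big(\sum_zZ_z^2\Big)^{1/2}.
$$
By \eqref{diag}, Lemma \ref{good} and the Cauchy--Schwarz inequality, the mean of the last expression over $\cG$ tends to zero. Using Lemma \ref{good} once more, we conclude that
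$$
\EE\,1_\cG S_\ell(G)\to\EE\theta^\ell\qquad\text{for every }\ell\geq1.
$$

Since $0\leq G_z\leq1$, the Bonferroni inequalities give, with $S_0=1$,
$$
\Big|\prod_z(1-G_z)-\sum_{\ell<J}\frac{(-1)^\ell}{\ell!}S_\ell(G)\Big|\leq\frac{S_J(G)}{J!}.
$$
Let first $R\to\infty$ and then $J\to\infty$. As $\theta$ is bounded on $R^2\supp\psi$, this proves \eqref{goal}. \qed

\section{Examples}\label{secex}

\subsection{Lemma}\label{explicit}
{\em Suppose $3\nmid L$. The vectors \eqref{example} are interlaced, and they remain so after adding any elements of $\ZZ[\frac13]^2$ to them.}

\begin{proof}
Let $j$ be large, and consider the vector whose indices have the parity of $j$. Truncating its series after the term of index $j$ gives a fraction $p/q$ with $q=9^{n_j}$, and the error is at most $3^{1-n_{j+2}}$. Here $3\nmid p_1$, and $p_2$ is exactly divisible by $3^{n_j}$. In particular $\gcd(q,2L\|p\|^2)=1$.

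Suppose $v\cdot p\equiv0\bmod q$ and $\|v\|<3^{n_j}$. Then $3^{n_j}\mid v_1$, so $v_1=0$. It follows that $3^{n_j}\mid v_2$, so $v=0$. This proves (b).

It also shows that, for $0<\|v\|<3^{n_j}$, the scalar product of $v$ with our vector is at least $1/(2q)$ away from the integers. For large $v$, take the least such $j$ of the given parity. Then
$$
\|v\|^{1/5}\geq3^{n_{j-2}/5}\geq\log(2q),
$$
which proves \eqref{weak}.

Given $R$, choose $j$ with $n_{j+1}\leq(\log R)^2<n_{j+2}$. The error is then at most $R^{-k}$, which is (a). Finally,
$$
\log q=2^{j!}\log9,\qquad(j+1)!\ll\log\log R\ll(j+2)!,
$$
which gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{dense}}
Fix $Q$ as in \ref{forms}. Every positive definite form is $Q\circ g$ for some invertible real matrix $g$. We can approximate $g$ by matrices $B/n$, where $n$ is a positive integer and $B$ is an integer matrix congruent to the identity modulo $3$. The values of the form $Q\circ(B/n)$ at $m-\alpha$, $m\in\ZZ^k$, are
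$$
n^{-2}Q(m'-B\alpha),\qquad m'\in\cL=B\ZZ^k .
$$
The index of $\cL$ is prime to $3$, and the factor $n^{-2}$ does not affect the $X_j$. By Theorem \ref{main} and Lemma \ref{explicit}, Poisson statistics hold for almost every $B\alpha$ on each of a dense family of parallel affine subspaces of dimension $k-4$. \qed

\end{document}
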